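\documentclass[11pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[margin=3.3cm]{geometry}
\usepackage{hyperref}

\algrenewcommand{\algorithmicrequire}{\textbf{Input:}}
\algrenewcommand{\algorithmicensure}{\textbf{Output:}}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
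\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Self-Dual Configurations and Rationality in Genus Ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of curves of genus ten is stably rational, and that the moduli space of $n$-pointed curves of genus ten is rational for $1\leq n\leq 9$. The upper bound on $n$ is optimal. We also show that the moduli space of odd spin curves of genus ten is birational to the quotient of $\P^{27}$ by a linear action of the symmetric group on nine letters. In particular, it is unirational. The proofs rest on the \emph{self-dual configurations} that hyperplanes cut on canonical curves, where we allow the points to collide. Along the way, we give an algorithm that recovers a general curve of genus ten from any one of its hyperplane sections.
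\end{abstract}

\maketitle

\section{Introduction}

A hyperplane cuts a canonical curve of genus $g$ in a self-dual configuration of $2g-2$ points in $\P^{g-2}$. Such configurations are classical \cite{Coble,DO,EP}. Their matroids are studied in \cite{GHSV}, and Geiger, K\"uhn, and Vlad \cite{GKV} describe the matroid combinatorially when the curve degenerates to a graph curve. Behind both papers lies the question of how much the section remembers about the curve: \cite{GKV} asks which graphs share a matroid, and \cite{GHSV}, following \cite{Pet}, asks how to lift a configuration back to a curve. Self-dual configurations are parametrized by orthogonal matrices, so a good answer to the lifting problem should yield coordinates on moduli spaces of curves. In this paper, we find such coordinates in genus ten.

We work over $\CC$. A variety is \emph{rational} if it is birational to a projective space, and \emph{stably rational} if its product with some projective space is rational. Severi showed in 1915 that $\cM_g$ is unirational for $g\leq 10$. It is rational for $g\leq 6$, and Mukai's models present $\cM_7$, $\cM_8$, and $\cM_9$ birationally as quotients of Grassmannians; see the survey \cite{Verra}. In genus ten, Mukai's construction only reaches a divisor. For the spaces $\cM_{g,n}$ of curves with $n$ ordered marked points, rationality results with $g\leq 6$ appear in \cite{CF,BCF}. The space $\cM_{10,n}$ is shown to be unirational for $n\leq 3$ in \cite{BCF}. Its Kodaira dimension is negative for $n\leq 9$ \cite{FP} and zero for $n=10$ \cite{BM}. To our knowledge, none of the spaces $\cM_{10,n}$ with $n\geq 0$ was known to be stably rational.

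\begin{customthm}{\ref{thm:pointed}}
The moduli space $\cM_{10,n}$ is rational for $1\leq n\leq 9$.
\end{customthm}

\begin{customthm}{\ref{thm:stable}}
The moduli space $\cM_{10}$ is stably rational. More precisely, $\cM_{10}\times\P^{45}$ is rational.
\end{customthm}

For $n\geq 10$, the space $\cM_{10,n}$ dominates $\cM_{10,10}$, so it is not even unirational. Thus, Theorem~\ref{thm:pointed} settles the rationality problem for pointed curves of genus ten.

Our method also applies to the moduli space $\cS_g^-$ of curves with an odd theta characteristic. Farkas and Verra proved that $\cS_g^-$ is uniruled for $g\leq 11$ and of general type for $g\geq 12$, and that it is unirational for $g\leq 9$ \cite{FV14,FV26}. We obtain the next case, together with an explicit model.

\begin{customthm}{\ref{thm:spin}}
Let $\St$ be the standard $8$-dimensional representation of the symmetric group $\fS_9$. Then $\cS_{10}^-$ is birational to $\P(\wedge^2\St)/\fS_9$. In particular, $\cS_{10}^-$ is unirational. Moreover, $\cS_{10}^-\times\P^7$ is rational.
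\end{customthm}

The closest earlier work is the recent preprint \cite[Section~6]{SA}. It proves that a general self-dual configuration of $18$ points in $\P^8$ is a hyperplane section of a canonical curve of genus ten, and that this curve is unique up to projective equivalence. Combined with the parametrization in \cite{DO}, this already implies that $\cM_{10,n}$ is unirational for $n\leq 9$. Our theorems need two further ingredients. First, we let the points collide. A general $n$-pointed curve has a distinguished hyperplane, which has contact of order $10-n$ at the first marked point and passes through the others. Likewise, a general odd spin curve has a hyperplane that is tangent at nine points. We show that \emph{every} hyperplane section of a general curve, reduced or not, determines the curve. As in \cite{SA}, this relies on Wahl's vanishing theorem \cite{Wahl}, and the idea of controlling an extension by its first-order part comes from \cite{Wahl,CDS}. Second, we turn the resulting quotients of orthogonal Grassmannians into quotients of linear representations. For Theorems~\ref{thm:pointed} and~\ref{thm:stable} these representations are triangular, so a theorem of Miyata \cite{Miyata} applies.

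Several questions remain. We do not know whether $\cM_{10}$ and $\cS_{10}^-$ are themselves rational. It would also be interesting to know which self-dual matroids of rank nine occur as sections of the curves in Definition~\ref{def:general}, and which multiplicities such sections can have.

Section~\ref{sec:curves} states the genericity conditions that we impose on a curve and verifies one of them on a graph curve. Section~\ref{sec:recover} reconstructs the curve from a hyperplane section. Section~\ref{sec:selfdual} uses self-duality to translate this into a statement about orthogonal Grassmannians. The first two theorems are proved in Section~\ref{sec:rational}, and spin curves are treated in Section~\ref{sec:spin}.

\section{Canonical Curves and Graph Curves}\label{sec:curves}

By a \emph{canonical curve} we mean a smooth, connected, non-hyperelliptic projective curve $C$ of genus $g$, embedded in $\P(V^\vee)=\P^{g-1}$ by $V=H^0(C,\omega_C)$. Here $\P(L)$ denotes the space of lines in $L$. We write $I\subset S=\Sym V$ for the homogeneous ideal of $C$ and $\cI$ for its ideal sheaf. By Noether's theorem, $A=S/I$ equals $\bigoplus_{k\geq 0}H^0(C,\omega_C^k)$. It is a two-dimensional Gorenstein domain with canonical module $A(1)$, and $\dim I_2=\binom{g-2}{2}$.

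\subsection{Wahl-General Curves}
For a homogeneous ideal $J$ in a polynomial ring $R$, consider the graded module
$$N(J)=\Hom_R(J,R/J).$$
Differentiation along a constant vector field defines an element of $N(J)_{-1}$. We call these elements \emph{derivatives}. If $J$ is generated by quadrics, then an element of $N(J)_{-1}$ is determined by a linear map $J_2\to R_1$, and an element of $N(J)_{-2}$ by a linear map $J_2\to\CC$.

\begin{lemma}\label{lem:minus2}
Let $J$ be generated by quadrics, with $\dim J_2\geq 3$. If the derivatives have codimension at most one in $N(J)_{-1}$, then $N(J)_{-2}=0$.
\end{lemma}
\begin{proof}
Suppose that $0\neq\phi\in N(J)_{-2}$. Let $Q\subset J_2$ be the hyperplane on which $\phi$ vanishes, and let $s=\dim R_1$. The multiples $x\phi$ with $x\in R_1$ form an $s$-dimensional subspace of $N(J)_{-1}$, and they vanish on $Q$. This subspace meets the derivatives in dimension at least $s-1$. Hence, $Q$ is annihilated by $s-1$ linearly independent constant vector fields, so it consists of multiples of the square of a single linear form. This contradicts $\dim Q\geq 2$.
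\end{proof}

\begin{definition}\label{def:general}
A canonical curve $C$ of genus $g\geq 5$ is \emph{Wahl-general} if
\begin{itemize}
\item[(W1)] the ideal $I$ is generated by quadrics,
\item[(W2)] the Wahl map $\wedge^2V\to H^0(C,\omega_C^3)$, $\alpha\wedge\beta\mapsto\alpha\,d\beta-\beta\,d\alpha$, is surjective, and
\item[(W3)] $H^1(\P^{g-1},\cI^2(3))=0$.
\end{itemize}
\end{definition}

The next statement collects three known theorems.

\begin{proposition}\label{prop:general}
A general curve of genus $g=10$ or $g\geq 12$ is Wahl-general.
\end{proposition}
\begin{proof}
By Petri's theorem \cite[Section~III.3]{ACGH}, (W1) holds unless $C$ is trigonal or a plane quintic. Condition (W2) for the general curve of these genera is the main theorem of Ciliberto, Harris, and Miranda \cite{CHM}. Condition (W3) holds for the general curve of any genus $g\geq 3$ by \cite[Corollary~5.7]{Wahl}.
\end{proof}

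We use (W2) and (W3) in the following form, which is due to Wahl.

\begin{lemma}\label{lem:wahl}
Let $C$ be a canonical curve.
\begin{enumerate}[(a)]
\item If $C$ satisfies {\rm (W2)}, then every element of $N(I)_{-1}$ is a derivative.
\item If $C$ satisfies {\rm (W3)}, then $\Ext^1_A(I/I^2,A)_{-2}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The quotient of $N(I)_{-1}$ by the derivatives is the space $(T^1_A)_{-1}$. By \cite[Corollary~1.6]{Wahl}, it is dual to the cokernel of the Wahl map.

(b) Let $\mathfrak m$ be the irrelevant ideal of $A$. By graded local duality, the space $\Ext^1_A(I/I^2,A(1))_{-3}$ is dual to
$$H^1_{\mathfrak m}(I/I^2)_3=\operatorname{coker}\big(I_3\to H^0(\cI/\cI^2(3))\big),$$
and this cokernel embeds into $H^1(\cI^2(3))$.
\end{proof}

\subsection{A Graph Curve of Genus Ten}
Wahl proves (W3) by a calculation on pentagonal curves. In genus ten, a graph curve reduces it to a short count. We include this second proof because all of our theorems depend on (W3).

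Let $\Delta$ be a triangulation of the $2$-sphere with vertices $1,\dots,g+1$. Assume that $\Delta$ is \emph{flag}, i.e., every clique spans a face. Its Stanley--Reisner ideal is generated by the monomials $x_ix_k$ for the non-edges $ik$, and it defines an arithmetically Gorenstein union of planes with trivial dualizing sheaf. The section by $h=x_1+\dots+x_{g+1}$ is the canonically embedded graph curve $C_G$ of the trivalent graph $G$ dual to $\Delta$; see \cite{BE}. The ideal of $C_G$ in $\CC[x]/(h)$ is generated by the same monomials, and it has the same Hilbert function as the ideal of a canonical curve. We say that a cubic form is \emph{singular along} a curve if all of its partial derivatives lie in the ideal of the curve.

\begin{lemma}\label{lem:cubics}
Suppose that $\Delta$ has $a$ triples of pairwise non-adjacent vertices and $b$ pairs of vertices at distance at least three. Then the cubics on $\{h=0\}$ that are singular along $C_G$ form a space of dimension at most $a+b$.
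\end{lemma}
\begin{proof}
Let $\Theta$ be the span of the $1$-forms $x_ix_k\,dx_j$, where $ik$ is a non-edge and $j$ is arbitrary. Let $F\in\CC[x]_3$ represent a cubic that is singular along $C_G$. Then $dF\equiv h\xi+q\,dh$ modulo $\Theta$, where $q$ is a quadric and $\xi=\sum c_{ik}x_i\,dx_k$. We now change $F$ three times by multiples of $h$, adjusting $\xi$ each time. After subtracting $hq$, we have
\begin{equation}\label{eq:dF}
dF\equiv h\xi \pmod{\Theta}.
\end{equation}
On the coordinate $3$-space of a triangle of $\Delta$, all forms in $\Theta$ pull back to zero. There, $F$ is singular along $h=0$, so it is divisible by $h^2$. The quotient is the restriction of $m=\sum f_ix_i$, where $f_i$ is the coefficient of $x_i^3$ in $F$. After subtracting $h^2m$, the cubic $F$ pulls back to zero on each of these $3$-spaces, and hence so does $\xi$. Thus, $c_{ik}=0$ unless $ik$ is a non-edge. For a non-edge we have $d(hx_ix_k)\equiv h(x_i\,dx_k+x_k\,dx_i)$, so a third change makes the matrix $c$ skew-symmetric.

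Let $ik$ be a non-edge whose ends have a common neighbor $j$. Compare the coefficients of $x_ix_j\,dx_k$ and of $x_jx_k\,dx_i$ in \eqref{eq:dF}. Both $c_{ik}$ and $c_{ki}$ equal the coefficient of $x_ix_jx_k$ in $F$, so they vanish. Therefore, $c$ lies in a space of dimension $b$. If $c=0$, then $dF\in\Theta$, so every monomial of $F$ is a product of three distinct, pairwise non-adjacent variables. Hence, the pairs $(F,c)$ obtained in this way lie in a space of dimension at most $a+b$.
\end{proof}

\begin{example}
Contract one edge of the icosahedron. The result is a flag triangulation with $11$ vertices, $27$ edges, and $18$ triangles, so $g=10$. One vertex has degree six, two have degree four, and eight have degree five. By inclusion-exclusion,
$$a=\tbinom{11}{3}-27\cdot 9+(15+2\cdot 6+8\cdot 10)-18=11.$$
An antipodal pair of the icosahedron stays at distance three exactly when the contracted edge lies in the link of one of its members. Thus, $b=2$. In a smoothing of $C_G$, the spaces of quadrics containing the curves form a vector bundle. By Lemma~\ref{lem:cubics} and semicontinuity, a general curve $C$ of genus ten has $h^0(\cI^2(3))\leq 13$.

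The bundle $\cI/\cI^2(3)$ has rank $8$ and degree $234$. Its first cohomology is Serre dual to $N(I)_{-2}$, which vanishes by (W1), (W2), and Lemmas~\ref{lem:minus2} and~\ref{lem:wahl}~(a). Hence, $h^0(\cI/\cI^2(3))=162$. Since $\dim I_3=175$ and $H^1(\cI(3))=0$, we get
$$h^1(\cI^2(3))=162-175+h^0(\cI^2(3))\leq 0.$$
This is (W3).
\end{example}

\section{Recovering a Curve from a Hyperplane Section}\label{sec:recover}

The following theorem makes no assumption on the hyperplane. For a general hyperplane section in genus ten, the uniqueness of the curve is proved in \cite[Section~6]{SA}.

\begin{theorem}\label{thm:recover}
Let $C,C'\subset\P^{g-1}$ be canonical curves, with $C$ Wahl-general. If a hyperplane $H$ satisfies $C\cap H=C'\cap H$ as schemes, then there is a projective transformation that fixes $H$ pointwise and maps $C$ onto $C'$.
\end{theorem}
\begin{proof}
Choose coordinates $x_1,\dots,x_{g-1},t$ with $H=\{t=0\}$. Let $I$ and $I'$ be the ideals of the two curves, and let $J\subset R=\CC[x_1,\dots,x_{g-1}]$ be the saturated ideal of $C\cap H$. The rings $A=S/I$ and $S/I'$ are Cohen--Macaulay, and $t$ is a non-zero-divisor on both. Hence, setting $t=0$ gives isomorphisms $I/tI\cong J\cong I'/tI'$. By (W1) and Nakayama's lemma, $J$ and $I'$ are generated by quadrics. Moreover,
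$$N(J)=\Hom_S(I,R/J)=\Hom_S(I',R/J).$$
Since $I$ and $I'$ contain no linear forms, every $q\in J_2$ has unique lifts
$$q+t\,\ell(q)+t^2c(q)\in I_2\qquad\text{and}\qquad q+t\,\ell'(q)+t^2c'(q)\in I'_2,$$
with $\ell(q),\ell'(q)\in R_1$ and $c(q),c'(q)\in\CC$. The maps $\ell$ and $\ell'$ are induced by $\partial/\partial t$, so they belong to $N(J)_{-1}$.

Apply $\Hom_A(I/I^2,-)$ to $0\to A(-1)\xrightarrow{\,t\,}A\to R/J\to 0$. In degree $-1$, this gives an exact sequence
$$N(I)_{-1}\longrightarrow N(J)_{-1}\longrightarrow\Ext^1_A(I/I^2,A)_{-2}.$$
By Lemma~\ref{lem:wahl}, the space $N(J)_{-1}$ is therefore spanned by $\ell$ and the derivatives $\partial/\partial x_i$. It follows from Lemma~\ref{lem:minus2} that $N(J)_{-2}=0$. It also follows that
$$\ell'=a\,\ell+\sum_i b_i\,\partial/\partial x_i\qquad\text{for some }a,b_1,\dots,b_{g-1}\in\CC.$$

Let $\psi$ be the substitution $x_i\mapsto x_i+b_it$, $t\mapsto at$, and let $I''$ be the ideal generated by $\psi(I)$. If $a\neq 0$, then $I''$ defines the image of $C$ under a projective transformation that fixes $H$ pointwise. If $a=0$, then $I''$ defines a cone, and $S/I''\cong(R/J)[t]$. In both cases, $t$ is a non-zero-divisor on $A''=S/I''$, and $A''/tA''=R/J$. By construction, $I''$ is generated by quadrics of the form
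$$q+t\,\ell'(q)+t^2c''(q),\qquad q\in J_2.$$
Thus, the natural map $I'\to A''$ sends the lift of $q$ to $t^2(c'(q)-c''(q))$. Since these lifts generate $I'$, the image lies in $t^2A''$. Dividing by $t^2$ and then reducing modulo $t$, we obtain an element of $\Hom_S(I',R/J)_{-2}=N(J)_{-2}=0$. Hence, $c'=c''$ and $I'=I''$. As $C'$ is not a cone, we have $a\neq 0$.
\end{proof}

The proof shows that the curve can be found by solving two linear systems; see Algorithm~\ref{alg:lift}. Indeed, any $\ell$ chosen in the first step comes from a projective image of $C$. The coefficients $c(q_i)$ of that curve satisfy the conditions in the third step, because $t$ is a non-zero-divisor on its coordinate ring. They are the only solution, because $N(J)_{-2}=0$.

\begin{algorithm}[ht]
\caption{Lifting a hyperplane section to its curve}\label{alg:lift}
\begin{algorithmic}[1]
\Require{A basis $q_1,\dots,q_s$ of $J_2$, where $J$ is the ideal of a hyperplane section of a Wahl-general curve.}
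\Ensure{Equations of the curve, up to projective transformation.}
\State compute $N(J)_{-1}$ and choose an element $\ell$ that is not a derivative
\State for each generating syzygy $\sum u_iq_i=0$, find forms $v_i$ with $\sum u_i\ell(q_i)=\sum v_iq_i$
\State find $c_1,\dots,c_s\in\CC$ with $\sum u_ic_i-\sum v_i\ell(q_i)\in J$ for all of these syzygies
\State \Return $q_i+t\,\ell(q_i)+t^2c_i$ for $i=1,\dots,s$
\end{algorithmic}
\end{algorithm}

\begin{remark}
Some hypothesis on $C$ is necessary. Two hyperplane sections of a K3 surface in $\P^g$ have a hyperplane section in common, but they need not be isomorphic.
\end{remark}

\section{Self-Duality}\label{sec:selfdual}

From now on, $g=10$. By Proposition~\ref{prop:general}, we can fix a dense open set $\cU\subset\cM_{10}$ of Wahl-general curves without non-trivial automorphisms. It carries a universal curve. Let $\mu=(m_1,\dots,m_k)$ be a list of positive integers with sum $18$. We consider the \emph{stratum}
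$$\cP_\mu=\big\{(C,p_1,\dots,p_k)\in\cM_{10,k}\ \big|\ C\in\cU\text{ and }\textstyle\sum m_ip_i\text{ is a canonical divisor}\big\}.$$
By results of Masur and Veech, every component of a stratum of holomorphic differentials with $k$ distinct zeros has dimension $2g+k-1$; see \cite[Section~1]{KZ}. Dividing by scalars, we find that $\cP_\mu$ is empty or of pure dimension
\begin{equation}\label{eq:dim}
\dim\cP_\mu=18+k.
\end{equation}

We first describe the hyperplane sections abstractly. Let $E_m=\CC[z]/(z^m)$, and let $\lambda\colon E_m\to\CC$ extract the coefficient of $z^{m-1}$. The symmetric form $\langle a,b\rangle=\lambda(ab)$ is non-degenerate. Let $K_m$ be the group of those isometries of $E_m$ that can be written as $a\mapsto u\cdot\sigma(a)$, with a unit $u$ and an algebra automorphism $\sigma$. For any list $\mu$, we set
$$E_\mu=E_{m_1}\times\dots\times E_{m_k}\qquad\text{and}\qquad K_\mu=K_{m_1}\times\dots\times K_{m_k},$$
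where the factors of $E_\mu$ are mutually orthogonal.

\begin{lemma}\label{lem:group}
The group $K_\mu$ has dimension $\sum(m_i-1)$, and it preserves a complete flag in $E_\mu$.
\end{lemma}
\begin{proof}
It suffices to treat $K_m$. This group preserves the flag of ideals $(z^j)$. For each automorphism $\sigma$, there is a unique unit $w$ with $\lambda(\sigma^{-1}(y))=\lambda(wy)$ for all $y$. The map $u\cdot\sigma$ is an isometry if and only if $u^2=w$, and this equation has two solutions. Hence, $K_m$ is a double cover of $\operatorname{Aut}(E_m)$, which has dimension $m-1$.
\end{proof}

\begin{example}\label{ex:K}
We have $K_1=\{\pm1\}$. The space $E_2$ is a hyperbolic plane with isotropic basis $1,z$, and $K_2=\{\diag(u,u^{-1})\mid u\in\CC^*\}$.
\end{example}

Now let $(C,p_1,\dots,p_k)\in\cP_\mu$, and let $\eta$ be a differential with divisor $\Gamma=\sum m_ip_i$. The space $H^0(\omega_C|_\Gamma)$ is a free module of rank one over $H^0(\mathcal O_\Gamma)$, and it carries the symmetric form
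$$\langle\alpha,\beta\rangle_\eta=\sum_{i=1}^k\Res_{p_i}\frac{\alpha\beta}{\eta}.$$

\begin{definition}
A \emph{trivialization} is a linear isomorphism $\tau\colon H^0(\omega_C|_\Gamma)\to E_\mu$ with two properties. It is an isometry for some choice of $\eta$, and it is semilinear over an algebra isomorphism $\rho\colon H^0(\mathcal O_\Gamma)\to E_\mu$ that matches $p_i$ with the $i$-th factor. We identify trivializations that differ by a scalar.
\end{definition}

Trivializations exist: take local coordinates with $\eta=z^{m_i}dz$ at $p_i$, and send $a(z)\,dz$ to $a(z)$. This can be done locally in families, and $K_\mu/\{\pm1\}$ acts simply transitively on the trivializations of a given $\Gamma$. So the trivializations form a principal bundle $\widetilde\cP_\mu\to\cP_\mu$. It is algebraic, being a locally closed subset of the bundle with fibers $\P\big(\Hom(H^0(\omega_C|_\Gamma),E_\mu)\big)$. By \eqref{eq:dim} and Lemma~\ref{lem:group}, every component of $\widetilde\cP_\mu$ has dimension
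$$(18+k)+(18-k)=36.$$

Let $\OG(E_\mu)$ be the variety of $9$-dimensional isotropic subspaces of $E_\mu$. It is smooth of dimension $\binom92=36$. It has two connected components, which are interchanged by any isometry of determinant $-1$. The restriction $V\to H^0(\omega_C|_\Gamma)$ has kernel $\CC\eta$, and its image is isotropic by the residue theorem. We therefore obtain a morphism
$$\Lambda_\mu\colon\widetilde\cP_\mu\longrightarrow\OG(E_\mu),\qquad(C,p_1,\dots,p_k,\tau)\longmapsto\tau(V).$$
It is equivariant for $K_\mu$ and for the permutations of equal parts of $\mu$.

\begin{remark}
For $\mu=(1^{18})$, the subspace $\tau(V)$ is the row space of a $9\times 18$ matrix whose columns are the points of $\Gamma$. The equality $\tau(V)=\tau(V)^\perp$ is the reason why the matroid of these points is identically self-dual, as in \cite{GHSV,GKV}.
\end{remark}

\begin{theorem}\label{thm:open}
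For every $\mu$, the morphism $\Lambda_\mu$ is an open immersion. In particular, every irreducible component of $\cP_\mu$ is unirational.
\end{theorem}
\begin{proof}
Source and target have the same pure dimension, and the target is smooth. By Zariski's main theorem, and since we are in characteristic zero, it suffices to prove that $\Lambda_\mu$ is injective.

Suppose that $(C,p_i,\tau)$ and $(C',p_i',\tau')$ have the same image $U$. Since $\omega_C$ is basepoint-free, $U$ generates $E_\mu$ as a module. It therefore defines a morphism $\iota\colon\Spec E_\mu\to H=\P(U^\vee)$. The surjection $\tau\colon V\to U$ identifies $H$ with the hyperplane of $\P(V^\vee)$ that cuts out $\Gamma$, and $\rho$ identifies $\iota$ with the inclusion $\Gamma\subset H$. The same holds for $C'$. Choose an isomorphism $V\cong V'$ that commutes with the two surjections onto $U$. Then $C$ and $C'$ lie in the same $\P^9$, and both meet $H$ in the image of the closed embedding $\iota$.

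Theorem~\ref{thm:recover} gives a projective transformation that fixes $H$ pointwise and restricts to an isomorphism $f\colon C\to C'$. Since $f$ is the identity on the image of $\iota$, we have $f(p_i)=p_i'$ and $\rho\circ f^*=\rho'$. The pull-back of differentials $f^*\colon V'\to V$ induces our projective transformation, so it acts on the common quotient $U$ by a scalar $c$. Thus, $\tau\circ f^*$ and $c\,\tau'$ are semilinear over $\rho'$ and agree on the image of $V'$. This image generates $H^0(\omega_{C'}|_{\Gamma'})$, so $\tau\circ f^*=c\,\tau'$. Hence, the two points of $\widetilde\cP_\mu$ coincide.
\end{proof}

\section{Rationality}\label{sec:rational}

We write $\sim$ for birational equivalence. Let a linear algebraic group $K$ act on a variety $X$, permuting its irreducible components transitively. Then $X/K$ denotes any variety whose function field is the field of invariant rational functions on $X$. We will repeatedly use the following consequence of Rosenlicht's theorem \cite[Section~2]{PV}. Suppose that a dense invariant open subset of $X$ admits a dominant invariant morphism to an irreducible variety $Y$ whose general fiber is a single orbit. Then $Y\sim X/K$.

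\begin{theorem}[Miyata \cite{Miyata}]\label{thm:miyata}
If a subgroup $K\subset\mathrm{GL}(L)$ preserves a complete flag in the finite-dimensional vector space $L$, then $\CC(L)^K$ is a purely transcendental extension of $\CC$.
\end{theorem}

\subsection{Orthogonal Frames}
Let $E$ be a vector space of dimension $d\geq 3$ with a non-degenerate symmetric form. A \emph{frame} is an unordered decomposition of $E$ into $d$ mutually orthogonal lines. The frames form the variety
$$\cF(E)\cong\mathrm O(d)/W_d,$$
where $W_d=\{\pm1\}^d\rtimes\fS_d$ is the group of signed permutation matrices. Since $W_d$ contains a reflection, $\cF(E)$ is irreducible, of dimension $\binom d2$. It is the variety of polar simplices of a quadric, which is known to be rational \cite{RS}. We need an equivariant version of this fact.

\begin{proposition}\label{prop:frames}
If an algebraic subgroup $K\subset\mathrm O(E)$ preserves a complete flag in $E$, then $\cF(E)/K$ is rational.
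\end{proposition}
\begin{proof}
Let $\CC v\subset\CC v+\CC w$ be the first two steps of the flag, and set
$$L=\{T\in\operatorname{End}(E)\mid T\text{ is self-adjoint and }Tv\in\CC v+\CC w\}\,/\,\CC\cdot\mathrm{id}.$$
The map $T\mapsto Tv$ from the self-adjoint operators to $E$ is surjective, because every linear functional is of the form $\beta(v,\cdot)$ for some symmetric bilinear form $\beta$. Therefore,
$$\dim L=\tbinom{d+1}{2}-(d-2)-1=\tbinom d2+1.$$
The group $K$ acts on $L$ by conjugation.

\emph{Claim:} There is a $K$-equivariant birational map $\cF(E)\dashrightarrow\P(L)$.

Given a frame, choose an orthonormal basis $e_1,\dots,e_d$ along its lines, and let $v_i$ and $w_i$ be the coordinates of $v$ and $w$. Call the frame \emph{good} if all $v_i$ are non-zero and the ratios $w_i/v_i$ are distinct. Equivalently, $\langle e_i,v\rangle\neq0$ and $\langle e_i\wedge e_j,v\wedge w\rangle\neq0$ for all $i\neq j$. The $\mathrm{SO}(E)$-orbits of $e_i$ and $e_i\wedge e_j$ span $E$ and $\wedge^2E$, respectively. So each of these finitely many inequalities holds for a general $\mathrm{SO}(E)$-translate of the basis. Hence, the good frames form a dense open set. This set is $K$-invariant, as it only depends on the flag.

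For a good frame, the operators that are diagonal in the frame and send $v$ into $\CC v+\CC w$ are precisely the linear combinations of the identity and
$$\diag(w_1/v_1,\dots,w_d/v_d).$$
They define a point of $\P(L)$. This assignment is a $K$-equivariant morphism. It is injective, because the frame consists of the eigenlines of any operator representing the point. As $\dim\cF(E)=\dim\P(L)$, the claim follows.

The representation $L$ is a subquotient of $E\otimes E^\vee$, so $K$ preserves a complete flag in $L$. So does $K\times\CC^*$, where $\CC^*$ acts by scaling. By Theorem~\ref{thm:miyata}, the quotient $\P(L)/K\sim L/(K\times\CC^*)$ is rational.
\end{proof}

\subsection{Pointed Curves}
The idea is to split the hyperplane section into two halves of degree nine, which play the roles of a basis and its complement. The first half is supported on the marked points, and the second half becomes a frame.

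\begin{theorem}\label{thm:pointed}
The moduli space $\cM_{10,n}$ is rational for $1\leq n\leq 9$.
\end{theorem}
\begin{proof}
Let $\nu=(10-n,1^{n-1})$. This list has $n$ entries and sum nine. Let $\mu=(\nu,1^9)$, so that $E_\mu=E_\nu\oplus\CC^9$ and $K_\mu=K_\nu\times\{\pm1\}^9$. The group $\fS_9$ permutes the last nine parts of $\mu$.

Let $(C,p_1,\dots,p_n)$ be general, and let $D=(10-n)p_1+p_2+\dots+p_n$. Since $p_1$ is not a Weierstrass point, $h^0(\omega_C(-(10-n)p_1))=n$. Each further general point imposes one more condition, so $h^0(\omega_C(-D))=1$. Thus, there is a unique effective divisor $D'$ such that $D+D'$ is canonical. By \eqref{eq:dim}, the finitely many strata with fewer than $n+9$ distinct zeros have dimension less than $27+n=\dim\cM_{10,n}$. Hence, $D'$ consists of nine distinct points, none of which is marked. This shows that the forgetful map $\cP_\mu\to\cM_{10,n}$ is dominant, and that its general fiber is one $\fS_9$-orbit. Consequently, the general fiber of $\widetilde\cP_\mu\to\cM_{10,n}$ is one orbit of $K_\nu\times W_9$.

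By Theorem~\ref{thm:open}, $\widetilde\cP_\mu$ is a non-empty invariant open subset of $\OG(E_\mu)$. Any such subset is dense, since a single sign change interchanges the two components. We conclude that
$$\cM_{10,n}\sim\OG(E_\mu)/(K_\nu\times W_9).$$

The subspaces $U\in\OG(E_\mu)$ with $U\cap E_\nu=0$ form another non-empty invariant open subset. They are the graphs of the linear maps $\gamma\colon\CC^9\to E_\nu$ with $\langle\gamma x,\gamma y\rangle=-\langle x,y\rangle$. Such a map sends the coordinate axes to a frame of $E_\nu$. Every frame arises in this way, and two maps give the same frame if and only if they differ by an element of $W_9$. The construction commutes with $K_\nu$, so
\begin{equation}\label{eq:model}
\cM_{10,n}\sim\cF(E_\nu)/K_\nu.
\end{equation}
The right-hand side is rational by Lemma~\ref{lem:group} and Proposition~\ref{prop:frames}.
\end{proof}

\begin{example}
For $n=9$, the model \eqref{eq:model} is $\cF(\CC^9)/\{\pm1\}^9$, and we can write down coordinates. A general frame consists of the eigenlines of a unique symmetric matrix $T$ with diagonal entries $1,2,\dots,9$. Indeed, prescribing the diagonal is a square linear system for the eigenvalues. At the standard frame, and hence at a general one, it has a unique solution with distinct entries. The signs act by $T_{ij}\mapsto\epsilon_i\epsilon_jT_{ij}$. Therefore, the function field of $\cM_{10,9}$ is freely generated by the $36$ monomials
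$$T_{1j}^2\quad(2\leq j\leq 9)\qquad\text{and}\qquad T_{1i}T_{ij}T_{1j}\quad(2\leq i<j\leq 9).$$
To obtain the curve, apply Algorithm~\ref{alg:lift} to the nine coordinate points of $\P^8$ together with the nine eigenlines of $T$. The coordinate points are the marked points.
\end{example}

\subsection{Curves without Marked Points}
Here we have no distinguished hyperplane. We compensate by choosing a complete flag of differentials, and we treat all $18$ points as a frame.

\begin{theorem}\label{thm:stable}
The moduli space $\cM_{10}$ is stably rational. More precisely, $\cM_{10}\times\P^{45}$ is rational.
\end{theorem}
\begin{proof}
The spaces $V=H^0(C,\omega_C)$ form a vector bundle of rank ten on $\cU$. Let $Y\to\cU$ be its bundle of complete flags. It is Zariski locally trivial with rational fibers of dimension $45$, so $Y\sim\cM_{10}\times\P^{45}$.

Let $\mu=(1^{18})$, so that $E_\mu=\CC^{18}$. Let $X$ be the variety of flags $U_1\subset\dots\subset U_9$ of isotropic subspaces with $\dim U_i=i$. A general differential has simple zeros, so $\widetilde\cP_\mu$ is non-empty. By Theorem~\ref{thm:open}, it is a dense $W_{18}$-invariant open subset of $\OG(\CC^{18})$. If $U_9$ lies in this subset, then it determines a curve $C\in\cU$ and, up to a scalar, a surjection $\tau\colon V\to U_9$. The preimages of $0,U_1,\dots,U_9$ form a complete flag in $V$. This defines a $W_{18}$-invariant morphism from a dense open subset of $X$ to $Y$.

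Consider a point of $Y$ whose flag begins with a differential with simple zeros. Its preimages in $X$ correspond to the choices of an ordering of the zeros and of a trivialization. These form one $W_{18}$-orbit. Hence, $Y\sim X/W_{18}$.

By Witt's theorem, $X=\mathrm O(18)/B$, where $B$ is the stabilizer of one isotropic flag. Thus, $Y$ is birational to the quotient of $\mathrm O(18)$ by $W_{18}$ on one side and by $B$ on the other. Dividing by $W_{18}$ first, we get
$$Y\sim\cF(\CC^{18})/B.$$
The group $B$ preserves a complete flag, namely $U_1\subset\dots\subset U_9\subset U_8^\perp\subset\dots\subset U_1^\perp$. So $Y$ is rational by Proposition~\ref{prop:frames}.
\end{proof}

\section{Odd Spin Curves}\label{sec:spin}

The space $\cS_{10}^-$ parametrizes pairs $(C,\theta)$ with $\theta^{\otimes2}\cong\omega_C$ and $h^0(\theta)$ odd. It is irreducible of dimension $27$, and finite over $\cM_{10}$. Let $\St\subset\CC^9$ be the subspace of vectors with coordinate sum zero.

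\begin{theorem}\label{thm:spin}
The moduli space $\cS_{10}^-$ is birational to $\P(\wedge^2\St)/\fS_9$. In particular, it is unirational. Moreover, $\cS_{10}^-\times\P^7$ is rational.
\end{theorem}
\begin{proof}
Let $\mu=(2^9)$. The pairs $(C,D)$ with $C\in\cU$, $D$ effective, and $2D$ canonical are covered by strata with at most nine distinct zeros. By \eqref{eq:dim}, these have dimension at most $27$, and only $\cP_\mu$ can attain this bound. Hence, a general $(C,\theta)$ has $h^0(\theta)=1$, and the unique divisor $D\in|\theta|$ is reduced.

Write $E_\mu=\CC^9\oplus z\CC^9$. Both summands are isotropic. For a point of $\widetilde\cP_\mu$ with $D=p_1+\dots+p_9$ and image $U$, we have
$$U\cap z\CC^9\cong H^0(\omega_C(-D))/\CC\eta.$$
As $\omega_C(-D)\cong\mathcal O_C(D)$, this intersection is zero exactly when $h^0(D)=1$. The subspaces $U\in\OG(E_\mu)$ with $U\cap z\CC^9=0$ are the graphs of the skew-symmetric $9\times9$ matrices. They form an open subset $\wedge^2\CC^9\subset\OG(E_\mu)$. By Theorem~\ref{thm:open}, a dense invariant open subset of $\wedge^2\CC^9$ therefore maps dominantly to $\cS_{10}^-$, and the general fiber is one orbit of $K_\mu\rtimes\fS_9$. By Example~\ref{ex:K}, this means that
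$$\cS_{10}^-\sim\wedge^2\CC^9\big/\big((\CC^*)^9\rtimes\fS_9\big),$$
where the torus rescales the rows and columns simultaneously, and $\fS_9$ permutes them simultaneously.

A general skew-symmetric $9\times 9$ matrix has a one-dimensional kernel. It is spanned by the vector of signed principal $8\times8$ Pfaffians, all of which are non-zero. Using the torus, we can arrange that the kernel is spanned by $(1,\dots,1)$. The subgroup that preserves this normalization is $\CC^*\times\fS_9$, where $\CC^*$ rescales the matrix. The skew-symmetric matrices that annihilate $(1,\dots,1)$ form the representation $\wedge^2\St$. This proves the first two assertions.

For the last one, we use the no-name lemma \cite[Section~2]{PV}: if a finite group $K$ acts faithfully on an irreducible variety $X$ and linearly on $L$, then $(X\times\P(L))/K\sim(X/K)\times\P(L)$. The group $\fS_9$ acts faithfully on both $\P(\wedge^2\St)$ and $\P(\St)$. Applying the lemma to each factor of their product gives
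$$\cS_{10}^-\times\P^7\sim\big(\P(\St)/\fS_9\big)\times\P^{27}.$$
The elementary symmetric functions identify $\P(\St)/\fS_9$ with the weighted projective space $\P(2,3,\dots,9)$, which is rational.
\end{proof}

\begin{remark}
The matrix of a general odd spin curve can be written down directly. Let $\eta$ have divisor $2(p_1+\dots+p_9)$. For each $i$, choose a differential $\alpha_i$ that vanishes at all $p_j$ with $j\neq i$, but not at $p_i$. Up to the torus action, the matrix has the off-diagonal entries $\Res_{p_j}(\alpha_i\alpha_j/\eta)$. Theorem~\ref{thm:spin} says that these residues determine $(C,\theta)$, and that skew-symmetry is the only relation among them.
\end{remark}

\end{document}
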